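\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathbf A}\newcommand{\Qb}{\overline{\Q}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\ord}{ord}

\title[Central derivatives of Hecke L-functions]{On the central derivatives of Hecke L-functions of CM fields in anticyclotomic $\Z_p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a generic CM field of any degree and $p$ an odd ordinary prime. Let $\lambda$ be a self-dual Hecke character of weight one and root number $-1$. We prove that, in every anticyclotomic $\Z_p$-extension cut out by a $\Z_p^\times$-valued algebraic character, all but finitely many twists of $\lambda$ have a simple central zero. For $\lambda$ ordinary, we deduce that the cyclotomic derivative of the Katz $p$-adic L-function is non-zero along each such extension. This gives the analogue of Greenberg's conjecture on generic orders of vanishing for the family of odd powers of $\lambda$.
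\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a one-parameter family of self-dual motives, one expects almost every member to have the least central order of vanishing that its root number permits. For anticyclotomic twists of a Hecke character of an imaginary quadratic field, this is a theorem of Greenberg \cite{Gr1} and Rohrlich \cite{Ro}.

A CM field of degree $2d$ has $d$ anticyclotomic variables. The $\mu$-invariant formulas of Hida \cite{Hi} and Hsieh \cite{Hs} for root number $+1$, and of Burungale \cite{Bu} for root number $-1$, show that certain power series in these $d$ variables are non-zero. Such a series may still vanish along a given one-parameter family, for instance the family of odd powers of a character. Here we exclude this for all families of algebraic origin, when the CM field is generic.

We first fix the setting. Let $F$ be a totally real field of degree $d$ and $K/F$ a CM quadratic extension, with conjugation $c$ and quadratic character $\eta$. We view $\Qb$ inside $\C$ and put $I=\Hom(K,\Qb)$. Let $p$ be an odd prime and $\iota_p\colon\Qb\to\C_p$ an embedding. Our standing hypothesis is:

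\medskip\noindent
(ord) The primes of $F$ dividing $p$ are split in $K$.

\medskip\noindent
A CM type $\Sigma\subset I$ is \emph{$p$-adic} if $\iota_p\Sigma$ and $\iota_p\Sigma c$ induce disjoint sets of places. The main results also assume:

\medskip\noindent
(gen) Some element of $\Gal(\Qb/\Q)$ exchanges one pair $\{\sigma,\sigma c\}\subset I$ and fixes the rest of $I$.

\medskip\noindent
Equivalently, the Galois closure of $K$ has the maximal degree $2^d$ over that of $F$. This is the typical case for any $F$. It holds as soon as some rational prime splits completely in $F$ and exactly one prime of $F$ above it ramifies in $K$.

An algebraic Hecke character $\lambda$ of $K$ has infinity type $n\in\Z[I]$ if $\lambda_\infty(z)=z^n$. It is \emph{anticyclotomic} if it is trivial on $\A_F^\times$, and \emph{self-dual} if its restriction to $\A_F^\times$ is $\eta|\cdot|_{\A_F}$. For self-dual $\lambda$ the centre is $s=0$. We write $W(\lambda)=\pm1$ for the root number and put
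\[
r(\lambda)=\ord_{s=0}L(s,\lambda),\qquad \Phi(\lambda)=\{\sigma\in I: n_\sigma>0\}.
\]
The set $\Phi(\lambda)$ is a CM type. We say that $\lambda$ has \emph{weight one} if $n=\Phi(\lambda)$. Such characters correspond to CM abelian varieties.

Let $\Gamma^-\simeq\Z_p^d$ and $\Gamma^+\simeq\Z_p$ be the anticyclotomic and cyclotomic Galois groups of $K$. Suppose that the $p$-adic avatar of an algebraic character $\psi$ is a non-trivial homomorphism $\hat\psi\colon\Gamma^-\to1+p\Z_p$. It cuts out a $\Z_p$-extension $K_\psi/K$ with group $\Gamma_\psi$, which we call an extension \emph{of Hecke type}. These extensions correspond to the rational lines in a space with one coordinate for each prime of $F$ above $p$ (see \S3.2). When $p$ splits completely, they are dense among all anticyclotomic $\Z_p$-extensions.

\begin{thmA}
Assume {\rm(gen)}. Let $\lambda$ be self-dual of weight one and let $K_\psi/K$ be of Hecke type. Then
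\[
r(\lambda\nu)=\frac{1-W(\lambda)}2
\]
for all but finitely many finite order characters $\nu$ of $\Gamma_\psi$. In particular, if $W(\lambda)=-1$, then $L'(0,\lambda\nu)\ne0$ for all but finitely many $\nu$.
\end{thmA}

The type of $\lambda$ need not be $p$-adic, and there is no condition on conductors, discriminants or class numbers. Consequences for Mordell--Weil and Tate--Shafarevich groups are given in Corollary \ref{rank}.

For a $p$-adic CM type $\Sigma$, let $L_{\Sigma,\lambda}$ be the Katz $p$-adic L-function on $\Gamma^-\times\Gamma^+$, with cyclotomic variable $S$. As in \cite{Bu}, put $L'_{\Sigma,\lambda}=\partial_SL_{\Sigma,\lambda}|_{S=0}$.

\begin{thmB}
Assume {\rm(gen)}. Let $\lambda$ be self-dual of infinity type $\Sigma$ with $W(\lambda)=-1$. For every $K_\psi/K$ of Hecke type, the projection of $L'_{\Sigma,\lambda}$ to $\Gamma_\psi$ is non-zero.
\end{thmB}

For the statements on Selmer groups we use one more condition, which is automatic if $d$ is odd:

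\medskip\noindent
(nrm) $\eta_v(-1)=-1$ for some finite place $v$ of $F$.

\begin{corC}
Assume {\rm(gen)}. Let $\lambda$ be self-dual of infinity type $\Sigma$ and put $\lambda_k=\lambda^{2k+1}|\cdot|_{\A_K}^{-k}$. For all but finitely many $k\ge0$, the projection of $L_{\Sigma,\lambda_k}$ to $\Gamma^+$ vanishes at $S=0$ to order exactly $(1-W(\lambda_k))/2$. If {\rm(nrm)} also holds, the Bloch--Kato Selmer group $H^1_f(K,\hat\lambda_k)$ has this dimension for all but finitely many $k$.
\end{corC}

The theta series of the $\lambda_k$ have parallel weight $2k+2$. The corollary is the analogue, for these CM Hida families over $F$, of Greenberg's conjecture \cite{Gr2}.

The proof of Theorem A exploits the fact that its conclusion does not involve $\iota_p$, whereas the position of $\lambda$ in the $p$-adic weight space does. Suppose that $W(\lambda)=-1$. By (gen) we can choose $\iota_p$ so that the characters $\lambda\psi^k$ with $k\ge1$ belong to a $p$-adic CM type $\Sigma$ differing from $\Phi(\lambda)$ at exactly one embedding. They have root number $+1$. The characters $\lambda\nu$ then lie just outside the interpolation range for $\Sigma$, and we show that
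\[
L_{\Sigma,\lambda}(\nu)\ne0\ \Longrightarrow\ r(\lambda\nu)=1 .
\]
It remains to find one $k$ with $L(0,\lambda\psi^k)\ne0$. For this we pass to an auxiliary split prime $q$ and vary the embedding $\Qb\to\C_q$. Vanishing along one line then spreads to the whole $q$-adic anticyclotomic space, contrary to the theorem of Hida and Hsieh. Theorem B follows from Theorem A, the $p$-adic Gross--Zagier formula and a transcendence argument.

For $d>1$, the earlier results with finitely many exceptions known to us concern the tower ramified at a single prime of $F$ of degree one. See Burungale--Disegni \cite{BD} for root number $-1$ and Burungale--He--Tian--Ye \cite{BHTY} for root number $+1$. In larger towers one has generic non-vanishing \cite{CV,AN,Bu,BD}. A tower of Hecke type may be ramified at every prime above $p$. Its $n$-th layer then gives $p^n$ L-functions of degree $2d$ with conductors as large as $p^{2dn}$, a very thin family from the analytic point of view.

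Several of our tools are borrowed. The displayed implication extends Rubin's formula \cite{Ru}, and proves the case $r=\delta=1$ of the order of vanishing prediction in \cite[\S1.2]{BD} when $p$ is unramified in $F$ (Theorem \ref{rubin}). The use of an auxiliary Rankin--Selberg product follows Bertolini--Darmon--Prasanna \cite{BDP} and \cite{BD}, and the underlying formulas are those of \cite{YZZ,LZZ,Di}. The analytic subgroup theorem is applied to logarithms of Heegner points by Burungale--Skinner--Wan \cite{BSW}. The use of transcendence for $p$-adic heights in the CM case is due to Bertrand \cite{Be}.

Some hypothesis like (gen) is needed. Let $\lambda$ and $\psi$ be base changes from an imaginary quadratic field to a biquadratic one. Then $L(s,\lambda\nu)$ is a product of two L-functions, and both may have root number $-1$. Theorem \ref{general} records the weaker condition that we actually use. We do not treat anticyclotomic $\Z_p$-extensions which are not of Hecke type, so we do not obtain finiteness in the full $\Z_p^d$-extension. Nor do we treat complex derivatives in higher weight.

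Section 2 proves the criterion of Rubin type. Section 3 proves Theorem A and derives the growth of ranks. Section 4 proves Theorem B and Corollary C.

\medskip\noindent\textbf{Notation.}
The avatar of a character $\lambda$ of type $n$ is $\hat\lambda(x)=\iota_p(\lambda(x))x_p^n$ on finite ideles. It is a Galois character through the geometrically normalised reciprocity map. For $\tau\in\Gal(\Qb/\Q)$, the conjugate $\lambda^\tau$ has type $\tau n$, and its avatar for $\iota_p\tau^{-1}$ is again $\hat\lambda$. Given $\iota_p$, we extend it to an isomorphism $\C\simeq\C_p$ and suppress it. We write $\sigma\mid w$ if $\iota_p\sigma$ induces the place $w$. For $\sigma\in\Sigma$, let $\Sigma^\sigma$ be the CM type obtained from $\Sigma$ by replacing $\sigma$ with $\sigma c$.

\section{Adjacent CM types}

This section relates the Katz function of $\Sigma$ to complex derivatives at characters of type $\Sigma^\sigma$. Hypothesis (gen) is not used.

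\subsection{Auxiliary characters}
We collect the facts on Hecke characters that will be needed.

\begin{lm}\label{char}
\begin{enumerate}
\item There is an anticyclotomic character with prescribed components, almost all trivial, at the archimedean and the non-split finite places of $F$.
\item An anticyclotomic character of finite order has the form $\chi/\chi^c$ with $\chi$ of finite order.
\item Every $u\in\Z[I]$ with $u_{\sigma c}=-u_\sigma$ is the type of a character $\xi$ whose avatar factors through $\Gamma^-$. Any such $\xi$ is trivial at the non-split finite places, and for self-dual $\lambda$,
\begin{equation}\label{sign}
W(\lambda\xi)=(-1)^{\#(\Phi(\lambda)\setminus\Phi(\lambda\xi))}\,W(\lambda).
\end{equation}
\item Let $\lambda$ be self-dual of weight one and $r\in\{0,1\}$. There is a self-dual $\lambda'$ of the same infinity type with $r(\lambda')=r$.
\end{enumerate}
\end{lm}

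\begin{proof}
Let $U$ be the norm one torus of $K/F$. Through $x\mapsto x/x^c$, anticyclotomic characters are the characters of $U(F)\backslash U(\A_F)$.

(1) The product of the $U(F_v)$ over the non-split places is compact and injects into this quotient. Hence its characters extend.

(2) Let $\overline{K^\times}$ be the closure of $K^\times$ in the finite ideles. The group $\overline{K^\times}/K^\times$ is uniquely divisible. The action of $c$ on it is trivial, since the units of $F$ have finite index in those of $K$. So an element of $\overline{K^\times}$ of norm one lies in $K^\times$. Thus the compact group $U(F)\backslash U(\A_{F,f})$ injects into $\Gal(K^{\rm ab}/K)$, and its characters extend to characters $\chi$ of finite order.

(3) By (1) there is an anticyclotomic $\xi_0$ of type $u$. Some power $\hat\xi_0^{\,m}$ has torsion-free pro-$p$ image, so it factors through $\Gamma^-$. It has an $m$-th root among the $\C_p^\times$-valued characters of $\Gamma^-$. This root differs from $\hat\xi_0$ by a character of finite order, and gives $\xi$. Non-split finite places have trivial decomposition group in $\Gamma^-$, whence the second assertion.

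For \eqref{sign}, let $\lambda^*=\lambda|\cdot|_{\A_K}^{-1/2}$ and choose $\delta\in K^\times$ with $\delta^c=-\delta$. Then $W(\lambda)$ is the product over the places of $F$ of the signs
\[
s_v(\lambda)=W(\lambda_v^*)/\lambda^*_v(\delta)
\]
(cf.\ \cite[Lemma 3.1]{Bu}). At split places $s_v=1$. At non-split finite places $s_v$ is unchanged by $\xi$. The character $(z/|z|)^m$ of $\C^\times$ has root number $i^{|m|}$. So at an archimedean place, $s_v(\lambda)$ is, up to a fixed sign, the sign of ${\rm Im}\,\sigma(\delta)$ for the $\sigma\in\Phi(\lambda)$ above $v$. The formula follows.

(4) Let $v$ be an inert place where $\lambda$ is unramified. There $s_v$ is a constant times $(-1)^a$, with $a$ the conductor exponent. By (1), we may twist $\lambda$ by a character of conductor exponent one at $v$ which is trivial at all other non-split places. This changes the root number, so both root numbers occur in the given infinity type. The automorphic induction of $\lambda^*$ is cuspidal with trivial central character. By \cite[Thm.~B]{FH} it has a quadratic twist with central order of vanishing $(1-W(\lambda))/2$. Quadratic twists coming from $F$ preserve self-duality and the infinity type.
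\end{proof}

\subsection{The Katz $p$-adic L-function}
Here we state the two properties of this function on which we rely.

Let $\Sigma$ be a $p$-adic CM type, $\Sigma_p$ the set of places it induces and $\mathfrak C$ an ideal prime to $p$. Katz \cite{Ka} and Hida--Tilouine \cite{HT} construct a bounded measure $\mathcal L_{\mathfrak C,\Sigma}$ on the ray class group modulo $\mathfrak Cp^\infty$. For a self-dual $\lambda$ of \emph{any} infinity type, with prime-to-$p$ conductor $\mathfrak C$, and a character $\varepsilon$ of $\Gamma^-\times\Gamma^+$, put
\[
L_{\Sigma,\lambda}(\varepsilon)=\int\hat\lambda\varepsilon\,d\mathcal L_{\mathfrak C,\Sigma}.
\]
Thus $L_{\Sigma,\lambda}(\hat\xi\varepsilon)=L_{\Sigma,\lambda\xi}(\varepsilon)$ whenever $\hat\xi$ factors through $\Gamma^-$.

If $\lambda$ has type $\Sigma+\kappa(1-c)$ with $\kappa\in\Z_{\ge0}[\Sigma]$, then
\begin{equation}\label{katz}
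L_{\Sigma,\lambda}(1)=C_0\,\Omega^\kappa\,\kappa!\;L(0,\lambda)
\prod_{w\in\Sigma_p\text{ or }w\mid\mathfrak F}\frac{\lambda_w(2\vartheta)}{\epsilon(0,\lambda_w)}
\prod_{w\in\Sigma_p}\frac1{L(0,\lambda_{\bar w})L(1,\lambda_w^{-1})}
\end{equation}
(\cite[Thm.~II]{HT}, \cite[\S4]{Hs}). Here $C_0\in\C_p^\times$, $\Omega\in(\C_p^\times)^\Sigma$, $\vartheta\in K^\times$ and the divisor $\mathfrak F$ of $\mathfrak C$ depend only on $\Sigma$ and $\mathfrak C$. For $\varepsilon$ of finite order, $L_{\Sigma,\lambda}(\varepsilon)$ is given by the same formula with $\lambda\varepsilon$ in place of $\lambda$. At unramified places $\lambda(w)$ has complex absolute value $Nw^{-1/2}$, so no local factor vanishes. Hence
\begin{equation}\label{iff}
L_{\Sigma,\lambda}(1)=0\iff L(0,\lambda)=0\qquad\text{if }\Phi(\lambda)=\Sigma .
\end{equation}

\begin{prop}[Hida, Hsieh]\label{hsieh}
Suppose that $p$ is unramified in $F$. If $\lambda$ is self-dual with $\Phi(\lambda)=\Sigma$ and $W(\lambda)=1$, then $L_{\Sigma,\lambda}$ is non-zero on $\Gamma^-$.
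\end{prop}

\begin{proof}
For infinity type $\Sigma$, the anticyclotomic $\mu$-invariant is finite by \cite[Thm.~A]{Hs}. The general case is a translate of this one, by Lemma \ref{char}(3).
\end{proof}

\subsection{Heegner points}\label{heeg}
We now attach a pair of algebraic points to a character of root number $-1$.

Let $\lambda$ be self-dual of weight one, with type $\Phi$ and $W(\lambda)=-1$. Fix a self-dual $\lambda_0$ of type $\Phi$ with $r(\lambda_0)=0$. Write $\lambda/\lambda_0=\chi/\chi^c$ with $\chi$ of finite order. Both steps are possible by Lemma \ref{char}. Put $\phi=\lambda\chi^{-1}$, and let $\pi$ be the automorphic induction of $\phi|\cdot|_{\A_K}^{-1/2}$. It is cuspidal of parallel weight two, with central character $\chi^{-1}|_{\A_F^\times}$. For every Hecke character $\varepsilon$ of $K$,
\begin{equation}\label{fact}
L(s+\tfrac12,\pi,\chi\varepsilon)=L(s,\lambda\varepsilon)\,L(s,\lambda_0\varepsilon^c).
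\end{equation}
The pair $(\pi,\chi)$ has root number $-1$. As in \cite[Ch.~1]{YZZ}, its local root numbers determine a Shimura curve $X/F$, a simple abelian variety $A/F$ parametrised by $X$, and a $K$-scheme $Y\subset X$ of CM points. Let $M={\rm End}^0(A)$, embedded in $\Qb$ by $\pi$.

Choose a CM field $L\subset\Qb$ containing $M$ and the values of $\phi$ and $\chi$ on finite ideles. Let $f\colon X\to A$ and $f'\colon X\to A^\vee$ be parametrisations. Averaging them over $Y$ against $\chi$ and $\chi^{-1}$ gives Heegner points
\[
P\in B(K)\otimes\Q,\qquad Q\in B^\vee(K)\otimes\Q,
\]
where $B/K$ is the corresponding twist of $A\otimes_ML$ by $\chi$. We let $L$ act on $B^\vee$ by dual endomorphisms. By \eqref{fact}, the Gross--Zagier formula \cite[Thm.~1.2]{YZZ} and the positivity of the N\'eron--Tate height,
\begin{equation}\label{gz}
\begin{split}
r(\lambda)=1&\iff P\ne0\text{ for some }f\\
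&\iff\langle aP,Q\rangle_{\rm NT}\ne0\text{ for some }f,f'\text{ and }a\in L .
\end{split}
\end{equation}

For an $L\otimes\Qb$-module $N$, let $N^\circ$ be the summand on which $L$ acts by its inclusion in $\Qb$. The compatible system of $B$ is the sum of two algebraic characters with complementary CM types. By the theorems of Casselman and Faltings, $B$ is $L$-linearly isogenous to a product $B_1\times B_2$ with $2\dim B_j=[L:\Q]$. We replace $B$ by this product, and write $P=(P_1,P_2)$ and $Q=(Q_1,Q_2)$. Let $R\subset L$ be an order acting on both factors. There are CM types $\Phi_1,\Phi_2$ with $\{\Phi_1,\Phi_2\}=\{\Phi,\Phi c\}$ such that, for $\rho\in I$,
\begin{equation}\label{lie}
\Lie(\rho B_j)^\circ\ne0\iff\rho\in\Phi_j,\qquad
\Lie(\rho B_j^\vee)^\circ\ne0\iff\rho\notin\Phi_j .
\end{equation}
In particular $\Lie(\rho B)^\circ$ is a line. Let $\log_\rho P$ be the component on this line of the $p$-adic logarithm of $\rho P$. Define $\log_\rho Q$ in the same way.

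We shall twice use the $p$-adic analytic subgroup theorem.

\begin{thm}[\cite{Ma}, \cite{FP}]\label{ast}
Let $G$ be a commutative algebraic group over $\Qb$, and let $x\in G(\Qb)$ lie in a compact subgroup of $G(\C_p)$. Let $V\subset\Lie G$ be a $\Qb$-subspace with $\log x\in V\otimes\C_p$. Then a non-zero multiple of $x$ lies in a connected algebraic subgroup $H/\Qb$ with $\Lie H\subset V$.
\end{thm}

If $R$ acts on $G$ and preserves $V$, we may take $H$ to be $R$-stable, by replacing it with $\sum_{a\in R}aH$.

\begin{lm}\label{log}
If $P_j\ne0$ and $\rho\in\Phi_j$, then $\log_\rho P\ne0$. If $Q_j\ne0$ and $\rho\notin\Phi_j$, then $\log_\rho Q\ne0$.
\end{lm}

\begin{proof}
Suppose that $\log_\rho P=0$. Apply Theorem \ref{ast} to $\rho B_j$, with $V$ the kernel of the projection to $\Lie(\rho B_j)^\circ$. A multiple of $\rho P_j$ lies in a proper $R$-stable abelian subvariety. This subvariety is zero, because $H_1(\rho B_j,\Q)$ has dimension one over $L$. So $P_j=0$ in $B_j(K)\otimes\Q$. The proof for $Q$ is the same.
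\end{proof}

\subsection{A criterion of Rubin type}
The following theorem is the main result of the section. The place induced by $\sigma$ may have any degree, so $\Sigma^\sigma$ need not be $p$-adic.

\begin{thm}\label{rubin}
Let $\Sigma$ be a $p$-adic CM type and $\sigma\in\Sigma$. Let $\lambda$ be self-dual of infinity type $\Sigma^\sigma$ with $W(\lambda)=-1$. If $L_{\Sigma,\lambda}(1)\ne0$, then $r(\lambda)=1$. The converse holds if $p$ is unramified in $F$.
\end{thm}

We use \S\ref{heeg} with $\Phi=\Sigma^\sigma$, and with one $\lambda_0$ for all such $\lambda$. By Lemma \ref{char}(3), after taking a power, there is an everywhere unramified $\xi$ of type $m(\sigma-\sigma c)$, with $m\ge1$, whose avatar factors through $\Gamma^-$. For $k\ge1$ we have
\[
\Phi(\lambda\xi^k)=\Sigma,\qquad\Phi(\lambda\xi^{-k})=\Sigma^\sigma .
\]
Since $\xi$ is trivial at non-split finite places, twisting $\chi$ by a power of $\xi$ preserves the local conditions at finite places which define $X$.

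Liu--Zhang--Zhang \cite[\S\S1.2--1.3]{LZZ} attach a rigid analytic function of the twisting character to $\pi$ and an embedding $K\to\C_p$. Their only condition is that the induced place of $F$ splits in $K$. Let $\mathscr L_\sigma$ and $\mathscr L_{\sigma c}$ be the functions for $\iota_p\sigma$ and $\iota_p\sigma c$. Their two main theorems give the following.

\smallskip
(a) Let $k\ge1$, and let $w$ be the place induced by $\sigma$, lying above $\mathfrak p$. Then
\[
\mathscr L_\sigma(\chi\hat\xi^k)=C(\pi)\,\Omega(\chi\hat\xi^k)\,
\frac{\epsilon(\frac12,\pi_{\mathfrak p}\otimes(\chi\xi^k)_{\bar w})}{L(\frac12,\pi_{\mathfrak p}\otimes(\chi\xi^k)_{\bar w})^2}\,
L(\tfrac12,\pi,\chi\xi^k),
\]
where $C(\pi)\ne0$ and $\Omega(\cdot)$ is the period ratio. The analogous formula holds for $\mathscr L_{\sigma c}(\chi\hat\xi^{-k})$.

(b) Regard $\log_\sigma P\cdot\log_{\sigma c}Q$ and $\log_{\sigma c}P\cdot\log_\sigma Q$ as bilinear forms in $(f,f')$. In some order, they are $\mathscr L_\sigma(\chi)$ and $\mathscr L_{\sigma c}(\chi)$ times non-zero bilinear forms.

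\smallskip
For (b), note that the two sets $Y^\pm$ of CM points in \cite{LZZ} are the fibres of $Y$ over $\sigma$ and $\sigma c$. Conjugating the embedding of $K$ exchanges them.

We also need the shape of the period ratio. In its definition, take the abstract conjugation $Y^+\to Y^-$ to be complex conjugation. The sections depending on the character then cancel. With $l=mk$, what remains is the $l$-th power of a constant, times a Petersson product of $(l-1)$-st Shimura--Maass derivatives of forms of weight two. By the usual formula for such a product,
\begin{equation}\label{period}
\Omega(\chi\hat\xi^k)=C_1C_2^{\,k}\,(mk)!\,(mk-1)!
\end{equation}
with non-zero $C_1,C_2$ independent of $k$.

Consider the two functions
\[
a_\lambda(k)=L_{\Sigma,\lambda}(\hat\xi^k),\qquad b_\lambda(k)=\mathscr L_\sigma(\chi\hat\xi^k).
\]
They are analytic for $k$ near $0$ in $\Z_p$.

\begin{lm}\label{b}
We have $b_\lambda(0)\ne0$ if and only if $r(\lambda)=1$.
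\end{lm}

\begin{proof}
If $b_\lambda(0)\neq0$, then $P\ne0$ for some $f$ by (b), and \eqref{gz} applies.

Conversely, let $r(\lambda)=1$. By \eqref{gz} there are $f,f'$ and $j$ with $P_j\ne0$ and $Q_j\ne0$. Let $\rho$ be the element of $\{\sigma,\sigma c\}$ in $\Phi_j$. Lemma \ref{log} gives $\log_\rho P\cdot\log_{\rho c}Q\ne0$. So one of $\mathscr L_\sigma(\chi)$ and $\mathscr L_{\sigma c}(\chi)$ is non-zero. For $k\ge1$ we have $W(\lambda\xi^{-k})=-1$ by \eqref{sign}. Hence $\mathscr L_{\sigma c}(\chi\hat\xi^{-k})=0$ by (a) and \eqref{fact}. Taking $k=p^n$ with $n\to\infty$ gives $\mathscr L_{\sigma c}(\chi)=0$.
\end{proof}

If $\Sigma^\sigma$ is not $p$-adic, the second factor of \eqref{fact} has no Katz function. We remove that factor by comparing two characters.

\begin{lm}\label{swap}
Let $\lambda,\lambda'$ be self-dual of type $\Sigma^\sigma$ and root number $-1$. If $a_\lambda(0)b_{\lambda'}(0)\ne0$, then $a_{\lambda'}(0)b_\lambda(0)\ne0$.
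\end{lm}

\begin{proof}
Let $k$ run through the powers $p^n$. Write $x(k)\sim y(k)$ if there are reals $\alpha,\beta>0$ with $|x(k)|_p=\alpha\beta^k|y(k)|_p$ for all large $n$.

We claim that all local factors in \eqref{katz} for $\lambda\xi^k$, and in (a), are $\sim1$. Since $\xi$ is unramified, the $\epsilon$-factors and the values at $2\vartheta$ are constants times $k$-th powers of constants. Each Euler factor has the form $1-t\,\xi(w)^{\pm k}$ with $w\mid p$. Here $t\ne1$, by its complex absolute value. If $\xi(w)$ is not a $p$-adic unit, the factor is $\sim1$ by the ultrametric inequality. Otherwise $w$ is induced by neither $\sigma$ nor $\sigma c$. Then $\xi(w)$ is a value of $\hat\xi$, so $\xi(w)^k\to1$ and the factor tends to $1-t\ne0$. This proves the claim.

From \eqref{katz}, \eqref{fact} and \eqref{period} we obtain
\[
a_\lambda(k)\sim(mk-1)!\,L(0,\lambda\xi^k),\qquad
b_\lambda(k)\sim a_\lambda(k)\cdot(mk)!\,L(0,\lambda_0\xi^{-k}).
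\]
The last factor is the same for $\lambda$ and $\lambda'$. Hence $a_{\lambda'}b_\lambda\sim a_\lambda b_{\lambda'}$, and the right side is $\sim1$ by hypothesis. In particular the analytic function $g=a_{\lambda'}b_\lambda$ has some finite order of vanishing $e$ at $0$. For large $n$ we get
\[
\alpha\beta^{p^n}=|g(p^n)|_p=\alpha'p^{-en}
\]
with $\alpha'>0$. This forces $\beta=1$ and $e=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rubin}]
Suppose that $a_\lambda(0)\ne0$. By Lemma \ref{char}(4) there is a $\lambda'$ of the same type with $r(\lambda')=1$. Then $b_{\lambda'}(0)\ne0$ by Lemma \ref{b}, so $b_\lambda(0)\ne0$ by Lemma \ref{swap}. Hence $r(\lambda)=1$.

Conversely, suppose that $r(\lambda)=1$ and that $p$ is unramified in $F$. By \eqref{sign}, $W(\lambda\xi)=1$. So $L_{\Sigma,\lambda}$ is non-zero on $\Gamma^-$ by Proposition \ref{hsieh}. Thus $a_{\lambda\nu}(0)\ne0$ for some $\nu$ of finite order. As $b_\lambda(0)\ne0$, Lemma \ref{swap} gives $a_\lambda(0)\ne0$.
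\end{proof}

\section{Proof of Theorem A}

In \S3.1 we produce a non-zero central value among the twists by powers of $\psi$. In \S3.2 we combine it with Theorem \ref{rubin}. Ranks are treated in \S3.3.

\subsection{Varying the embedding}
Call the type $u$ of an anticyclotomic character \emph{nondegenerate} if its conjugates under $\Gal(\Qb/\Q)$ span a space of dimension $d$.

\begin{prop}\label{line}
Let $\lambda$ be self-dual with $W(\lambda)=1$, and put $\Sigma=\Phi(\lambda)$. Let $\psi$ be anticyclotomic of nondegenerate type $u$, with $u_\sigma\ge0$ for all $\sigma\in\Sigma$. Then $L(0,\lambda\psi^k)\ne0$ for some $k\ge0$.
\end{prop}

\begin{proof}
Suppose that all these values vanish. Choose an odd prime $q$ which splits completely in $K$, and let $G\simeq\Z_q^d$ be the anticyclotomic Galois group at $q$. The type $\Sigma$ is $q$-adic for \emph{every} embedding $\Qb\to\C_q$. Fix one embedding $j$. Choose $\tau_1,\dots,\tau_d$ such that the $\tau_iu$ are linearly independent, and let $\psi_i$ be the avatar of $\psi$ for $j\tau_i$.

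A power of $\psi$ takes its values on finite ideles in the Galois closure of $K$, where $q$ splits completely. So after replacing $\psi$ by a power, each $\psi_i$ is a homomorphism $G\to1+q\Z_q$. On the local units at $q$, the function $\log\psi_i$ is the linear form with coefficients $\tau_iu$ in the coordinates $\log j\sigma(x)$, $\sigma\in I$. Hence
\[
(\psi_1,\dots,\psi_d)\colon G\longrightarrow(1+q\Z_q)^d
\]
has open image, and so is injective. Let $\mathcal Y_i$ be the group of finite order $\Qb$-valued characters of $G/\ker\psi_i$. By duality, $\mathcal Y_1\cdots\mathcal Y_d$ is the group $\mathcal Y$ of all finite order characters of $G$.

Put
\[
\mathcal Z=\{\nu\in\mathcal Y: L(0,\lambda\nu\psi^k)=0\text{ for all }k\ge0\}.
\]
This set contains $1$, and its definition involves no $q$-adic embedding. Let $\nu\in\mathcal Z$ and $1\le i\le d$. Form the $q$-adic Katz function $L_{\Sigma,\lambda\nu}$ for the embedding $j\tau_i$, and project it to $G/\ker\psi_i\simeq\Z_q$. We have $\Phi(\lambda\nu\psi^k)=\Sigma$ for $k\ge0$. So by \eqref{iff} the projection vanishes at the infinitely many characters $\psi_i^k$. By Weierstrass preparation it is zero. Evaluating it at $\nu'\psi_i^k$ with $\nu'\in\mathcal Y_i$, and using \eqref{iff} again, we find that $\nu\nu'\in\mathcal Z$.

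Thus $\mathcal Z$ is stable under every $\mathcal Y_i$, so $\mathcal Z=\mathcal Y$. The $q$-adic function $L_{\Sigma,\lambda}$ therefore vanishes at all finite order characters of $G$. This contradicts Proposition \ref{hsieh} for the prime $q$.
\end{proof}

\subsection{Extensions of Hecke type}
We describe the possible types of $\psi$, and then prove a more precise form of Theorem A.

Let $K_\psi$ be of Hecke type and let $u\ne0$ be the type of $\psi$. For $w\mid p$, the linear form $\sum_{\sigma\mid w}u_\sigma\,\iota_p\sigma$ on $K_w$ is the differential of $\hat\psi$, so it takes values in $\Q_p$. By Galois invariance and independence of characters, $u_\sigma$ depends only on the place induced by $\sigma$. Conversely, if an anticyclotomic character has such a type, then the avatar of a suitable power maps $\Gamma^-$ to $1+p\Z_p$. This is the parametrisation mentioned in the introduction. By (ord), there is a $p$-adic CM type $\Sigma$ with $u_\sigma\ge0$ for all $\sigma\in\Sigma$.

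\begin{thm}\label{general}
Let $\psi$, $u$ and $\Sigma$ be as above, with $u$ nondegenerate. Let $\lambda$ be self-dual of weight one. Assume one of the following:
\begin{enumerate}
\item $W(\lambda)=1$, and $\Phi(\lambda)$ is Galois conjugate to $\Sigma$;
\item $W(\lambda)=-1$, and $\Phi(\lambda)$ is Galois conjugate to $\Sigma^\sigma$ for some $\sigma\in\Sigma$ with $u_\sigma>0$.
\end{enumerate}
Then $r(\lambda\nu)=(1-W(\lambda))/2$ for all but finitely many finite order characters $\nu$ of $\Gamma_\psi$.
\end{thm}

\begin{proof}
For $\tau\in\Gal(\Qb/\Q)$, we may replace
\[
(\iota_p,\psi,\Sigma,\sigma)\quad\text{by}\quad(\iota_p\tau^{-1},\psi^\tau,\tau\Sigma,\tau\sigma).
\]
This preserves $\hat\psi$, the field $K_\psi$ and all the hypotheses, and it leaves $\lambda$ unchanged. So we may assume that $\Phi(\lambda)=\Sigma$ in case (1) and $\Phi(\lambda)=\Sigma^\sigma$ in case (2).

In both cases $\Phi(\lambda\psi)=\Sigma$, and $W(\lambda\psi)=1$ by \eqref{sign}. Proposition \ref{line} for $\lambda\psi$, together with \eqref{iff}, gives $L_{\Sigma,\lambda}(\hat\psi^k)\ne0$ for some $k\ge1$. The projection of $L_{\Sigma,\lambda}$ to $\Gamma_\psi$ is thus non-zero and has finitely many zeros. Hence
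\[
L_{\Sigma,\lambda\nu}(1)=L_{\Sigma,\lambda}(\nu)\ne0
\]
for all but finitely many $\nu$. Moreover $W(\lambda\nu)=W(\lambda)$ by \eqref{sign}. We conclude by \eqref{iff} in case (1) and by Theorem \ref{rubin} in case (2).
\end{proof}

\begin{proof}[Proof of Theorem A]
The group $\Gal(\Qb/\Q)$ is transitive on $I$. So by (gen), for each $\sigma$ it contains an element $\tau_\sigma$ which exchanges $\sigma$ and $\sigma c$ and fixes the other embeddings. It follows that all CM types of $K$ are conjugate. Choose $\sigma$ with $u_\sigma>0$. Then $u-\tau_\sigma u=2u_\sigma(\sigma-\sigma c)$, and transitivity shows that $u$ is nondegenerate. Theorem \ref{general} applies.
\end{proof}

\subsection{Growth of ranks}
We combine Theorem A with the theorem of Gross--Zagier and Kolyvagin over $F$.

Assume (nrm), and let $v$ be a finite place with $\eta_v(-1)=-1$. If $\lambda$ is self-dual, then $\lambda_v^*$ does not factor through the norm, since otherwise $\eta_v$ would be a square. So the automorphic induction $\pi_\lambda$ of $\lambda^*$ is supercuspidal at $v$. In weight one it corresponds to a simple quotient $A_\lambda/F$ of the Jacobian of a Shimura curve.

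\begin{cor}\label{rank}
In the situation of Theorem A, assume {\rm(nrm)} and put $r=(1-W(\lambda))/2$. For all but finitely many $\nu$, the variety $A_{\lambda\nu}/F$ has rank $r\dim A_{\lambda\nu}$ and finite Tate--Shafarevich group. If $K_n$ is the $n$-th layer of $K_\psi/K$, then
\[
{\rm rank}\,A_\lambda(K_n)=2r\,p^n\dim A_\lambda+O(1).
\]
\end{cor}

\begin{proof}
Suppose that $r(\lambda\nu)=r$. As $\pi_{\lambda\nu}$ is supercuspidal at $v$, it has totally odd quadratic twists of both root numbers \cite{Wa}. By \cite[Thm.~B]{FH} there is a CM quadratic extension $K'\ne K$ of $F$ over which $\pi_{\lambda\nu}$ has analytic rank one. The Heegner point over $K'$ is non-torsion by \cite{YZZ}. The variety $A_{\lambda\nu}$ does not acquire complex multiplication over $K'$. So by \cite[Thm.~3.2]{Ne2}, over $K'$ it has rank one over its endomorphism field and finite Tate--Shafarevich group. Complex conjugation acts on the Heegner point by $-W(\lambda\nu)$, which gives the first assertion.

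By Faltings' theorem, ${\rm Res}_{K_n/F}(A_{\lambda/K_n})$ is isogenous to a product of varieties $A_{\lambda\nu}$. It has dimension $2p^n\dim A_\lambda$. The finitely many exceptional factors occur with multiplicity bounded in $n$. This gives the formula.
\end{proof}

\section{Non-vanishing of the cyclotomic derivative}

This section passes from the complex derivative to the $p$-adic one. Throughout, $\Sigma$ is a $p$-adic CM type.

\subsection{$p$-adic heights}
We compare the vanishing of $p$-adic and N\'eron--Tate heights, in the setting of \S\ref{heeg} with $\Phi=\Sigma$.

Let $h\colon B(K)\times B^\vee(K)\to\C_p$ be the $\circ$-component of the cyclotomic $p$-adic height of Zarhin and Nekov\'a\v r \cite{Za,Ne1}. We form it with $L$-stable splittings of the Hodge filtrations of $B_1$ and $B_2$. By \eqref{lie} there is no choice on the $\circ$-components, so $h$ is the canonical height used in \cite{Di}.

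\begin{prop}\label{height}
If $h(P,Q)=0$, then $\langle aP,Q\rangle_{\rm NT}=0$ for all $a\in L$.
\end{prop}

\begin{proof}
We may assume that $P$ and $Q$ are points. Let $T$ be the split torus with character group $R$. For $a\in R$, pull back the Poincar\'e biextension of $B_j\times B_j^\vee$ by $a\times1$. These pull-backs are additive in $a$ and form a biextension $\mathcal P_j$ by $T$. Its fibre over $Q_j$ is an extension $G_j$ of $B_j$ by $T$. Its fibre over $P_j$ is an extension $G'_j$ of $B_j^\vee$ by $T$. Both are semi-abelian varieties with an action of $R$. Choose $z_j\in\mathcal P_j(K)$ above $(P_j,Q_j)$. It is a point of both $G_j$ and $G_j'$.

We recall the description of heights by splittings \cite{MT,Za}. For each place $w$ of $K$ there is a unique continuous map
\[
n_w\colon\mathcal P_j(K_w)\to\Hom(R,\R)
\]
which is additive for both group laws and extends $\log|\cdot|_w$ on $T$. Up to normalisation, $\sum_wn_w(z_j)$ is the map $a\mapsto\langle aP_j,Q_j\rangle_{\rm NT}$.

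Let $e\colon\Lie T\to\Lie(T)^\circ\simeq\Qb$ be the projection. Up to a non-zero constant,
\[
h(P,Q)=\sum_j\sum_{w<\infty}h_w(z_j).
\]
Here $h_w\colon\mathcal P_j(K_w)\to\C_p$ is continuous and additive for both group laws. It is $R$-linear on $G_j$ and on $G_j'$, because the Hodge splittings are $L$-stable. For $w\mid p$ its restriction to $T(\mathcal O_w)$ is $\sum_{\sigma\mid w}e\circ\log\circ\,\sigma$.

For finite $w$, the value $n_w(z_j)$ lies in $\Hom(R,\Q)\log Nw$, and it is zero for almost all $w$. The class number of $K$ is finite. So after replacing $P$ and the $z_j$ by multiples and translating $z_j$ by $T(K)$, we have $n_w(z_j)=0$ for all finite $w$. Then $z_j$ lies in compact subgroups of $G_j(K_w)$ and of $G_j'(K_w)$. In particular $h_w(z_j)=0$ for $w\nmid p$.

For $\sigma\in I$ put
\[
G_{j,\sigma}=\begin{cases}\sigma G_j&\text{if }\sigma\notin\Phi_j,\\ \sigma G_j'&\text{if }\sigma\in\Phi_j.\end{cases}
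\]
By \eqref{lie}, $\Lie(G_{j,\sigma})^\circ=\Lie(T)^\circ$. So $e$ extends uniquely to an $R$-linear form on $\Lie G_{j,\sigma}$, defined over $\Qb$.

Let $w\mid p$. Since $\Phi_j$ is $p$-adic, all $\sigma\mid w$ select the same group, $G_j$ or $G'_j$. On its maximal compact subgroup, the homomorphism $h_w$ factors through the logarithm. It is therefore a sum over $\sigma\mid w$ of linear forms on $\Lie G_{j,\sigma}\otimes\C_p$. These forms are $R$-linear and agree with $e$ on $\Lie T$, so they equal $e$. We obtain
\begin{equation}\label{linear}
h(P,Q)=\sum_j\sum_{\sigma\in I}e\big(\log_{G_{j,\sigma}}(\sigma z_j)\big).
\end{equation}

Let $\mathcal G$ be the push-out of $\prod_{j,\sigma}G_{j,\sigma}$ along the product map $T^{4d}\to T$, and let $z\in\mathcal G(\Qb)$ be the image of $(\sigma z_j)_{j,\sigma}$. Again $e$ extends to $\Lie\mathcal G$, and \eqref{linear} reads $h(P,Q)=e(\log z)$.

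Suppose that this is zero. By Theorem \ref{ast}, a multiple of $z$ lies in a connected $R$-stable subgroup $H$ with $e(\Lie H)=0$. The maximal torus of $H$ is a proper $R$-stable subtorus of $T$. It is trivial, since $R\otimes\Q$ is a field. So $H$ is an abelian variety.

Let $K'$ be a number field over which all these objects are defined. For each place $w'$ of $K'$, let $n_{w'}\colon\mathcal G(K'_{w'})\to\Hom(R,\R)$ be the unique continuous homomorphism extending $\log|\cdot|_{w'}$ on $T$. It vanishes on the compact group $H(K'_{w'})$, so $n_{w'}(z)=0$. By uniqueness, $n_{w'}(z)=\sum_{j,\sigma}n_{w'}(\sigma z_j)$. Sum this over all $w'$. Each $\sigma$ contributes $[K':\sigma K]\sum_{j,w}n_w(z_j)$. Hence $\sum_{j,w}n_w(z_j)=0$, which is the assertion.
\end{proof}

\subsection{Proof of Theorem B}
We apply Proposition \ref{height} to the Heegner points.

\begin{prop}\label{deriv}
Let $\lambda$ be self-dual of infinity type $\Sigma$. If $r(\lambda)=1$, then $L'_{\Sigma,\lambda}(1)\ne0$.
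\end{prop}

\begin{proof}
At the place of $F$ below $w\in\Sigma_p$, the representation $\pi$ is nearly ordinary with unit character $\alpha=\phi_w|\cdot|^{-1}$. We have
\[
\alpha\chi_w=\lambda_w|\cdot|^{-1},\qquad \alpha\chi_{\bar w}=\lambda_{0,w}|\cdot|^{-1}.
\]
These characters are not unitary, so $\chi$ is not exceptional in the sense of \cite{Di}.

Let $\mathcal D(\varepsilon)$ be the value at $\chi\varepsilon$ of the $p$-adic Rankin--Selberg L-function of \cite[Thm.~A]{Di}, for $\varepsilon$ a character of $\Gamma^+$. It is a quotient of bounded functions and is regular at $\varepsilon=1$. The $p$-adic Gross--Zagier formula \cite[Thm.~B]{Di} expresses $h(P,Q)$ as a multiple of the derivative $\mathcal D'(1)$. By \eqref{gz} and Proposition \ref{height}, $h(P,Q)\ne0$ for some $f,f'$. So $\mathcal D'(1)\ne0$.

It remains to factor $\mathcal D$, as is done in \cite{BD}. Let $\varepsilon$ have large finite order. Then $\mathcal D(\varepsilon)$ is a constant times $L(\frac12,\pi,\chi\varepsilon)$ times a product of Gauss sums. For each $w\in\Sigma_p$ there are two, those of $\mu|\cdot|^{-1}$ with $\mu=(\lambda\varepsilon)_w$ and $\mu=(\lambda_0\varepsilon)_w$. Up to the normalisation of measures and additive characters, such a Gauss sum is
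\[
\epsilon(1,\mu^{-1})=\mu(-1)/\epsilon(0,\mu).
\]
We compare with \eqref{katz} and \eqref{fact}. There are $C\ne0$ and $\gamma\in\Gamma^+$ such that
\[
\mathcal D(\varepsilon)=C\,\varepsilon(\gamma)\,L_{\Sigma,\lambda}(\varepsilon)\,L_{\Sigma,\lambda_0}(\varepsilon)
\]
for all these $\varepsilon$, and hence identically. Since $L_{\Sigma,\lambda}(1)=0$, we get $\mathcal D'(1)=C\,L'_{\Sigma,\lambda}(1)L_{\Sigma,\lambda_0}(1)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem A there is a finite order character $\nu$ of $\Gamma_\psi$ with $r(\lambda\nu)=1$. Proposition \ref{deriv} gives $L'_{\Sigma,\lambda}(\nu)=L'_{\Sigma,\lambda\nu}(1)\ne0$.
\end{proof}

\subsection{Odd powers}
We end with the application to higher weights.

\begin{proof}[Proof of Corollary C]
Put $\psi_0=\lambda/\lambda^c$, so that $\lambda_k=\lambda\psi_0^k$. Its type $\Sigma-\Sigma c$ is constant on the embeddings inducing a given place above $p$. By \S3.2, some power $\psi=\psi_0^m$ defines an extension of Hecke type. Choose an $m$-th root $\hat\xi$ of $\hat\psi$ among the characters of $\Gamma_\psi$. Then $\psi_0=\xi\omega$, with $\omega$ anticyclotomic and $\omega^m=1$. Thus
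\[
\lambda_k=(\lambda\omega^k)\,\xi^k,\qquad W(\lambda_k)=W(\lambda\omega^k),
\]
the second equality by \eqref{sign}. The characters $\lambda\omega^k$ have infinity type $\Sigma$ and are finite in number. We may therefore fix one of them, say $\lambda'$, and consider the twists $\lambda'\xi^k$.

If $W(\lambda')=1$, then $L_{\Sigma,\lambda'}$ is non-zero on $\Gamma_\psi$ by Theorem A and \eqref{iff}. If $W(\lambda')=-1$, then $L_{\Sigma,\lambda'}(\hat\xi^k)=0$ for all $k\geq0$ by \eqref{iff}, while $L'_{\Sigma,\lambda'}$ is non-zero on $\Gamma_\psi$ by Theorem B. A non-zero bounded measure on $\Gamma_\psi$ vanishes at only finitely many of the $\hat\xi^k$. This proves the first assertion.

Now assume (nrm). Let $\mu$ be self-dual with $\Phi(\mu)=\Sigma$. Since $\hat\mu$ is pure of weight $-1$, its local $H^0$ and $H^2$ vanish at all finite places, and its local $H^1$ vanishes away from $p$. By its Hodge--Tate weights, the Bloch--Kato condition is all of $H^1$ at $\Sigma_p$ and is zero at the other places above $p$.

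Let $\Lambda$ be the Iwasawa algebra of $\Gamma_\psi$ over a sufficiently large coefficient ring. Let $\mathcal C$ be the mapping fibre of localisation, from the global cochain complex of $\hat\lambda'\otimes\Lambda$ with restricted ramification, to the local complexes at the places above $p$ outside $\Sigma_p$. It is a perfect complex whose formation commutes with specialisation. By the preceding paragraph, the $H^1$ of its specialisation at $\hat\xi^k\nu$ is $H^1_f(K,\hat\lambda'\hat\xi^k\nu)$, for $k\ge0$ and $\nu$ of finite order. As $\Lambda[1/p]$ is a principal ideal domain, the dimension of this $H^1$ is constant outside a finite set of characters. For $k=0$ and almost all $\nu$, it equals $(1-W(\lambda'))/2$ by Corollary \ref{rank} and Shapiro's lemma. It therefore has this value for $\nu=1$ and all but finitely many $k$.
\end{proof}

\end{document}
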